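\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Ulam's problem in a conjugacy class:\\ universality of empty and free boundary statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the first rows and columns of the Robinson--Schensted shape of a permutation drawn uniformly from a conjugacy class of $S_n$ with $O(\sqrt n)$ fixed points. We prove that their joint law depends on the class only through the numbers of fixed points and of $2$-cycles, up to an error $n^{o(1)}$ in Wasserstein distance. The fluctuations themselves are of order $n^{1/6}$. As a consequence, the Baik--Deift--Johansson theorem and its extension to the Airy point process hold in every class with few such cycles, for instance for products of disjoint $3$-cycles. The GOE and GSE laws attached to the Schur process with a free boundary hold in every class close to a class of involutions. For the longest decreasing subsequence, we obtain the GUE Tracy--Widom law whenever the cycles of length at least three contain a positive fraction of the non-fixed points.
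\end{abstract}

\section{Introduction}

This paper is about Ulam's problem for a permutation with prescribed cycle type. Let $\mu$ be a partition of $n$, with $m_j(\mu)$ parts equal to $j$, and let $\sigma_\mu$ be uniform among the permutations of cycle type $\mu$. The Robinson--Schensted correspondence associates with $\sigma_\mu$ a partition $\lambda$ of $n$. Its first row $\lambda_1$ is the length of a longest increasing subsequence of $\sigma_\mu$, and its first column $\lambda'_1$ is the length of a longest decreasing one. We ask how $\lambda_1,\lambda_2,\dots$ and $\lambda'_1,\lambda'_2,\dots$ fluctuate as $n\to\infty$.

Two situations are exactly solvable. If the permutation is uniform in $S_n$, the poissonized shape is a Schur process with empty boundaries \cite{OR}. If it is an involution, the poissonized shape has weight $\alpha^{oc(\lambda)}s_\lambda(\rho)$, where $\rho$ is a Plancherel specialization and the number $oc(\lambda)$ of odd columns equals the number of fixed points \cite{BR1}. This is a Schur process with one free boundary \cite{BBNV}. No comparable structure is known for other classes, not even for $\mu=(3,3,\dots,3)$.

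We show that the edge of the shape is sensitive only to the two kinds of cycles which make up the free boundary. All cycles of length at least three can be exchanged for one another at a cost $n^{o(1)}$, however many of them there are. The determinantal and pfaffian limit laws of the two solvable situations are therefore universal.

\paragraph{Context and motivations.}
For a uniform permutation, Baik, Deift and Johansson \cite{BDJ} proved that $(\lambda_1-2\sqrt n)/n^{1/6}$ converges to the GUE Tracy--Widom law. The first rows converge jointly to the Airy point process \cite{BOO,Joh,Oko}. For involutions, Baik and Rains \cite{BR2} found the GSE and GOE laws, and a family interpolating between them as the number of fixed points passes through $\sqrt n$. Betea, Bouttier, Nejjar and Vuleti\'c \cite{BBNV} obtained this family as the case $u=0$ of the distributions $F_{u,v}$ which govern the edge of the Schur process with a free boundary. These results all rest on exact formulas.

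The closest earlier work on other classes is due to Kammoun and to Dubach. Kammoun \cite{Kam} proved the GUE and Airy limits for conjugation-invariant permutations whose \emph{total} number of cycles is $o(n^{1/6})$. His proof merges the cycles one at a time, at a bounded cost each, so it stops at that threshold. Dubach \cite{Dub} realized $\sigma_\mu$ by a planar point process, and deduced laws of large numbers and the Vershik--Kerov--Logan--Shepp limit shape without a bound on the total number of cycles. To our knowledge, the fluctuations were not known for any class with more than $n^{1/6}$ cycles, apart from involutions and their perturbations in $o(n^{1/6})$ places.

We use Dubach's construction, and compare classes by Lindeberg's replacement method. That method was brought to last passage percolation, in thin rectangles, by Suidan \cite{Sui}, following Chatterjee \cite{Cha}. Here we have to make $n$ replacements, so each must cost about $1/n$. The main new ingredient is a second moment bound for the set of places visited by nearly optimal subsequences (Proposition~\ref{prop:key}). It is proved by a finite energy argument, and holds in all the dependent models met along the way. For decreasing subsequences we combine it with the noise sensitivity of the directed landscape, due to Himwich and Parekh \cite{HP}.

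\paragraph{Outline.}
Section~\ref{sec:main} states the invariance principle and its applications. Section~\ref{sec:chains} proves the second moment bound. Section~\ref{sec:cut} deduces the invariance principle and its two corollaries. Section~\ref{sec:lds} treats decreasing subsequences. Section~\ref{sec:conc} says which regimes remain open. Some routine estimates are gathered in the Appendix.

\section{Main results}\label{sec:main}

\subsection{The invariance principle}

For a permutation $\sigma$ of shape $\lambda$, set
\[
\mathbf{E}_k(\sigma):=(\lambda_1,\dots,\lambda_k,\lambda'_1,\dots,\lambda'_k).
\]
For random vectors $X,Y$, the Wasserstein distance $W(X,Y)$ is the supremum of $|\E F(X)-\E F(Y)|$ over all functions $F$ which are $1$-Lipschitz for the sup norm.

\begin{thm}\label{thm:main}
Fix $k\ge1$, $A>0$ and $\eps>0$. There is a constant $C$ such that, for all $n$ and all partitions $\mu,\nu$ of $n$ with $m_1(\mu),m_1(\nu)\le A\sqrt n$,
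\begin{equation}\label{eq:main}
W\big(\mathbf{E}_k(\sigma_\mu),\mathbf{E}_k(\sigma_\nu)\big)\le Cn^{\eps}\Big(1+\frac{|m_2(\mu)-m_2(\nu)|}{\sqrt n}\Big)+C\,|m_1(\mu)-m_1(\nu)|.
\end{equation}
The same bound holds if $\sigma_\nu$ is replaced by a uniform permutation of $S_n$, and $m_1(\nu),m_2(\nu)$ by $0$.
\end{thm}

There is no assumption on the cycles of length at least three, and none on the number of $2$-cycles. The error is much smaller than the fluctuations. For example, the expected length of the longest increasing subsequence of a product of $n/3$ disjoint $3$-cycles is within $O(n^\eps)$ of that of a uniform permutation.

\subsection{Applications}

We write $F_{\rm GUE}$, $F_{\rm GOE}$ and $F_{\rm GSE}$ for the Tracy--Widom laws, normalized as in \cite{BR2}. We let
\[
r(\mu):=n-m_1(\mu)-2m_2(\mu)
\]
be the number of points in cycles of length at least three.

\subsubsection{Few short cycles: the empty boundary}

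\begin{cor}\label{cor:gue}
Let $\sigma_n\in S_n$ be random, with a law invariant under conjugation. Suppose that, for some $\eps>0$,
\[
m_1(\sigma_n)/n^{1/6}\to0\quad\text{and}\quad m_2(\sigma_n)/n^{2/3-\eps}\to0\quad\text{in probability.}
\]
Then, for every $k$, the vector $\big((\lambda_i-2\sqrt n)/n^{1/6}\big)_{i\le k}$ converges in law to the $k$ largest points of the Airy point process. In particular $(\lambda_1-2\sqrt n)/n^{1/6}$ converges to $F_{\rm GUE}$. The same holds for the columns.
\end{cor}

This covers every sequence of classes without $1$-cycles and $2$-cycles. It also covers $w(\pi_1,\dots,\pi_d)$, where $w$ is any nontrivial element of a free group and the $\pi_i$ are independent uniform permutations. Indeed, $m_1$ and $m_2$ then converge in law \cite{Nic}.

\subsubsection{Almost involutions: the free boundary}

\begin{cor}\label{cor:free}
Let $\mu=\mu_n$ satisfy $r(\mu)=O(n^{2/3-\eps})$ for some $\eps>0$, and let $\chi_n=(\lambda_1-2\sqrt n)/n^{1/6}$.
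\begin{enumerate}
\item If $\limsup m_1(\mu)/\sqrt n<1$, then $\chi_n$ converges in law to $F_{\rm GSE}$.
\item If $m_1(\mu)=\sqrt n-2vn^{1/3}+o(n^{1/6})$ with $v\in\R$, then $\chi_n$ converges in law to the distribution $F_{0,v}$ of \cite{BR2,BBNV}. For $v=0$ this is $F_{\rm GOE}$.
\end{enumerate}
\end{cor}

\subsubsection{Decreasing subsequences}

For the first column we need no bound on the number of fixed points, and we can allow any proportion of $2$-cycles short of an involution.

\begin{thm}\label{thm:lds}
Let $\mu=\mu_n$ satisfy $\bar n:=n-m_1(\mu)\to\infty$, and let $\chi'_n=(\lambda'_1-2\sqrt{\bar n})/\bar n^{1/6}$.
\begin{enumerate}
\item If $\liminf r(\mu)/\bar n>0$, then $\chi'_n$ converges in law to $F_{\rm GUE}$.
\item If $r(\mu)=O(\bar n^{2/3-\eps})$ for some $\eps>0$, then $\chi'_n$ converges in law to $F_{\rm GOE}$.
\end{enumerate}
\end{thm}

\section{Nearly optimal chains}\label{sec:chains}

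\subsection{Preliminaries}

Throughout, $N:=\sqrt n$, and we may assume that $n$ is large. A quantity is \emph{negligible} if it is $O(N^{-b})$ for every $b$. Constants may depend on $k,K,A,\eps,\delta$, but never on $n$, on the diagram or on the rectangle $R$ below.

\paragraph{Diagrams.}
A \emph{diagram} $\Gamma$ is a finite directed graph in which all in-degrees and out-degrees are at most one. It is thus a disjoint union of paths and cycles, and loops are allowed. Give the vertices independent \emph{labels} $U_v$, uniform in $[0,N]$, and set
\[
\omega=\omega_\Gamma:=\{(U_v,U_w):(v,w)\text{ is an edge of }\Gamma\}\subset[0,N]^2 .
\]
Almost surely the abscissas are distinct, and so are the ordinates. The relative order of the points then defines a permutation.

If $\Gamma$ consists of $n$ isolated edges, this permutation is uniform. If $\Gamma$ is the graph of a permutation $\pi$ of type $\mu$, it is $\tau\pi\tau^{-1}$, where $\tau$ is the uniformly distributed ranking of the labels. So it has the law of $\sigma_\mu$. This is the construction of \cite{Dub}.

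We denote by $\D_n$ the set of diagrams with between $n/2$ and $2n$ edges, of which at most $A\sqrt n$ are loops.

\paragraph{Chains.}
Fix one of the two directions, increasing or decreasing. A \emph{chain} is a finite set of points which is strictly monotone in this direction, and an \emph{antichain} is one which is strictly monotone in the other direction. A \emph{family} is a collection of $k$ disjoint chains, possibly empty. Its \emph{size} is its total number of points.

All rectangles have sides parallel to the axes. Fix a rectangle $R\subset[0,N]^2$, and let $G(\omega)$ be the largest size of a family contained in $\omega\cap R$. For $R=[0,N]^2$, Greene's theorem \cite{Gre} says that $G$ equals $\lambda_1+\dots+\lambda_k$ or $\lambda'_1+\dots+\lambda'_k$, according to the direction. Adding a point to $\omega$ raises $G$ by $0$ or $1$.

For an integer $K\ge0$, let $P_K(\omega)$ be the set of $p\in R$ such that some family in $(\omega\cup\{p\})\cap R$ contains $p$ and has size greater than $G(\omega)-K$. We disregard the null set of points $p$ which share an abscissa or an ordinate with a point of $\omega$. Observe that
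\begin{equation}\label{eq:piv}
|S|\le K\ \text{ and }\ G(\omega\cup S\cup\{p\})\ne G(\omega\cup S)\quad\Longrightarrow\quad p\in P_K(\omega).
\end{equation}
Indeed, a largest family in $\omega\cup S\cup\{p\}$ then contains $p$ and has size greater than $G(\omega)$, and we may delete from it the points of $S$.

Let $\row(y)$ be the Lebesgue measure of $\{x:(x,y)\in P_K(\omega)\}$, and $\col(x)$ that of $\{y:(x,y)\in P_K(\omega)\}$.

\begin{prop}\label{prop:key}
For all $k,K,A$ and $\eps>0$ there is a constant $C$ such that, for every $\Gamma\in\D_n$, every $R$ and both directions,
\[
\E\int_0^N\row(y)^2\,dy\le CN^{1+\eps},\qquad \E\int_0^N\col(x)^2\,dx\le CN^{1+\eps}.
\]
\end{prop}

Reversing all edges of $\Gamma$ transposes $\omega$ and preserves the direction of chains. So it is enough to prove the first bound.

Fix $\delta\in(0,1/4)$, to be chosen at the end, and set
\[
a:=N^{-4\delta},\qquad \Lambda:=N^{\delta}/a=N^{5\delta}.
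\]
Two distinct points $(x,y),(x',y')$ form a \emph{close pair} if $|x-x'|\,|y-y'|<a$. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:reg}
There is an even integer $\ell=\ell(\delta)$ such that the following hold, uniformly in $\Gamma\in\D_n$.
\begin{enumerate}
\item[(a)] Outside an event of negligible probability, every open rectangle in $[0,N]^2$ of area at least $N^{\delta/2}$ contains a point of $\omega$.
\item[(b)] Outside an event of probability $O(N^{-3})$, no rectangle in $[0,N]^2$ of area at most $N^\delta$ contains $\ell/2$ disjoint close pairs of $\omega$.
\item[(c)] Outside an event of negligible probability, no chain in $\omega$ has more than $n^{3/4}$ points.
\item[(d)] For any given rectangle $B$ of area at most $1$, the probability that $|\omega\cap B|>N^\delta$ is negligible.
\end{enumerate}
\end{lem}

\subsection{Useful boxes}

A \emph{dyadic interval} is one of the form $[i2^{-j}N,(i+1)2^{-j}N]\subset[0,N]$. Let $a'$ be the number of the form $2^{-j}N^2$ in $(a/32,a/16]$. A \emph{box} is a product of two dyadic intervals, of area $a'$. Its \emph{shape} is the pair $(w,h)$ formed by its width and its height. There are $O(\log N)$ shapes. The boxes of shape $(w,h)$ tile the square, and they are arranged in horizontal \emph{strips} of height $h$.

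A box is \emph{$K$-useful} if it lies in the rectangle spanned by two consecutive points of one chain of a family in $\omega\cap R$ of size at least $G(\omega)-K$. Such a family is a \emph{witness} for the box. Any chain of new points inside the box can be inserted in the witness.

\begin{lem}\label{lem:cover}
Suppose that $R$ has area greater than $N^\delta$, and that $\omega$ has the properties (a) and (b). Then, for $N$ large, every $p\in P_K(\omega)$ lies within horizontal distance $4\Lambda w$ and vertical distance $32\Lambda h$ of a $K$-useful box, where $(w,h)$ is the shape of that box.
\end{lem}

\begin{proof}
Take a family of size greater than $G(\omega)-K$ which contains $p$. Let $q_1,\dots,q_m$ be the other points of the chain of $p$, in order. Let $q_0$ and $q_{m+1}$ be the two corners of $R$ which extend this chain.

We claim that if $p$ lies in the rectangle $Q$ spanned by $q_i$ and $q_j$, and $0<j-i\le\ell+1$, then $Q$ has area at most $N^\delta$. Suppose not, and let $b=\ell+K+1$. Cut $Q$ into $b\times b$ equal blocks, and consider the $b$ blocks along the diagonal from $q_i$ to $q_j$. Cut each of them into $(k+1)\times(k+1)$ equal cells. For $N$ large, every cell contains a point of $\omega$ in its interior, by (a). So each of the $b$ blocks contains an antichain of $k+1$ points. A chain meets an antichain at most once, so one of these points is outside the family.

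This gives a chain of $b$ unused points inside $Q$. Substitute it for the points of our chain strictly between $q_i$ and $q_j$. There are at most $\ell+1$ of those, and $p$ is one of them. The result is a family in $\omega\cap R$ of size greater than $G(\omega)$, which is absurd. The claim follows.

Applied to $Q=R$, the claim gives $m>\ell$. So we can choose $i$ such that $p$ lies in the rectangle $Q$ spanned by $q_i$ and $q_{i+\ell+1}$, and $Q$ has area at most $N^\delta$. The points $q_{i+1},\dots,q_{i+\ell}$ form $\ell/2$ disjoint pairs of consecutive points. By (b), one of these pairs spans a rectangle $g\subset Q$ of area at least $a$.

Let $W_g,H_g$ and $W_Q,H_Q$ be the widths and heights of $g$ and $Q$. Let $w\in(W_g/4,W_g/2]$ be a dyadic length. Then $h:=a'/w\le H_g/4$, so $g$ contains a box $B$ of shape $(w,h)$. Our family with $p$ removed has size at least $G(\omega)-K$, so $B$ is $K$-useful. Finally, $p$ and $B$ both lie in $Q$, and
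\[
W_Q\le\Lambda W_g\le4\Lambda w,\qquad H_Q\le N^\delta/w=N^\delta h/a'\le32\Lambda h.\qedhere
\]
\end{proof}

\subsection{Planting a chain}

For each labelling, fix in a measurable way one family of size $G(\omega)$ in $\omega\cap R$, and call it the \emph{optimal family}. Let $J\ge1$. A rectangle is \emph{$J$-crossed} if it contains two points of one chain of the optimal family whose abscissas differ by at least $1/(2J)$ of its width, and whose ordinates differ by at least $1/(2J)$ of its height. A box $B$ is \emph{$J$-marked} if $B$ or its transpose $B^T$ is $J$-crossed.

Marked boxes are few. Consider one chain and the boxes of one shape $(w,h)$. Almost surely, the portions of the chain lying in different boxes have disjoint horizontal ranges and disjoint vertical ranges. So the chain crosses at most $2J$ boxes in a strip, and at most $2JN/w$ boxes altogether. The same argument applies to the transposed boxes. Hence
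\begin{equation}\label{eq:count}
\begin{gathered}
\text{each strip contains at most $4kJ$ $J$-marked boxes of shape $(w,h)$,}\\
\text{and there are at most $4kJN/w$ such boxes in total.}
\end{gathered}
\end{equation}

We now show that a useful box can be turned into a marked one at small cost, while a second useful box stays useful. We cannot simply add points, because changing the two labels of an edge also moves the points of the adjacent edges. We shall arrange that these side effects contain no long chain.

\begin{lem}\label{lem:plant}
Given $K$, let $D$ be the least positive integer with $D^2-2kD-K>2k$. Set $J=D^2$ and $K'=K+3J$. Then, for all boxes $B$ and $B'$, possibly equal,
\[
\Prob(B\text{ and }B'\text{ are $K$-useful})\le CN^{5\delta J}\Prob(B\text{ is $J$-marked and }B'\text{ is $K'$-useful})+CN^{-10}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: the edges to be moved.} For an edge $e=(v,w)$ which is not a loop, let $V(e)$ consist of $v$, $w$, the predecessor of $v$ and the successor of $w$, when these exist. The set $V(e)$ meets $V(e')$ for at most seven edges $e'$. So there is a deterministic set $\mathcal S$ of at least $cn$ non-loop edges whose sets $V(e)$ are pairwise disjoint. Call the labels of $V(e)\setminus\{v,w\}$ the \emph{outer labels} of $e$. There are at most two of them.

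Choose a permutation $\tau$ of $\{1,\dots,J\}$ with no monotone subsequence longer than $D$, for instance $D$ decreasing blocks of length $D$ placed in increasing order. Cut $[0,N]$ into $J$ equal intervals, and let $I_i$ be the $\tau(i)$-th one. Say that $e\in\mathcal S$ has \emph{class} $i$ if all its outer labels lie in $I_i$; an edge without outer labels has every class. For fixed $i$, these events are independent and have probability at least $J^{-2}$. So, outside an event of negligible probability, each class contains at least $c'n$ edges.

Let $E$ be the event that this holds, that (c) of Lemma~\ref{lem:reg} holds, and that $B$ and $B'$ are $K$-useful. On $E$, fix a witness for $B$ and one for $B'$. Call a tuple $\mathbf e=(e_1,\dots,e_J)$ of distinct edges of $\mathcal S$ \emph{admissible} if, for each $i$, the edge $e_i$ has class $i$, and no edge sharing a vertex with $e_i$ (including $e_i$) gives a point of either witness. The witnesses have at most $2kn^{3/4}$ points, and each point rules out at most one edge of $\mathcal S$. So on $E$ there are at least $c''n^J$ admissible tuples.

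\emph{Step 2: the modification.} Cut $B$ into $2J\times2J$ equal cells. Let $B_1,\dots,B_J$ be every second cell, from left to right, on the diagonal which runs in the direction of chains. Take points $z_i=(x_i,y_i)$ in the interior of $B_i$. They form a chain $Z$. Let $U^{\mathbf e,z}$ be the labelling obtained from $U$ by giving the labels $x_i,y_i$ to the tail and the head of $e_i$, for each $i$. Let $\omega'$ be the new point set.

Suppose that $U\in E$ and that $\mathbf e$ is admissible. Then $\omega'$ is obtained from $\omega$ by deleting some points outside the witnesses, and adding at most $3J$ points. The added points are of four kinds:
\begin{itemize}
\item the points of $Z$;
\item points $(y_i,x_i)\in Z^T$, when $e_i$ lies on a $2$-cycle;
\item a set $X_1$ of points $(\alpha_i,x_i)$, where $\alpha_i\in I_i$ is an outer label;
\item a set $X_2$ of points $(y_i,\beta_i)$, where $\beta_i\in I_i$ is an outer label.
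\end{itemize}
The sequences $(x_i)$ and $(y_i)$ are monotone. By the choice of $\tau$, a chain therefore contains at most $D$ points of $X_1$ and at most $D$ points of $X_2$.

Inserting $Z$ in the witness for $B$ gives $G(\omega')\ge G(\omega)-K+J$. The optimal family of $\omega'$ has at most $G(\omega)$ points in $\omega$, and at most $2kD$ points in $X_1\cup X_2$. So it has at least $J-K-2kD>2k$ points in $Z\cup Z^T$. One of its $k$ chains thus contains two points of $Z$ or two points of $Z^T$. By the spacing of the cells $B_i$, the box $B$ is $J$-marked for $\omega'$.

Moreover, the witness for $B'$ survives, and $G(\omega')\le G(\omega)+3J$. So $B'$ is $K'$-useful for $\omega'$. We have shown that $U^{\mathbf e,z}$ belongs to the event $E'$ that $B$ is $J$-marked and $B'$ is $K'$-useful.

\emph{Step 3: the cost.} Let now $z_1,\dots,z_J$ be uniform in $[0,N]^2$, independent of each other and of $U$. For every fixed $\mathbf e$, the labelling $U^{\mathbf e,z}$ has the same law as $U$. Summing over all tuples of distinct edges of $\mathcal S$, we get
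\begin{align*}
c''n^J\Big(\frac{a'}{4J^2N^2}\Big)^J\Prob(E)
&\le\sum_{\mathbf e}\Prob\big(U\in E,\ \mathbf e\text{ is admissible},\ z_i\in B_i\text{ for all }i\big)\\
&\le\sum_{\mathbf e}\Prob\big(U^{\mathbf e,z}\in E',\ z_i\in B_i\text{ for all }i\big)\\
&=\sum_{\mathbf e}\Prob\big(U\in E',\ \text{the point of $e_i$ lies in $B_i$ for all }i\big)\\
&\le\E\big[\mathbf 1_{E'}\,|\omega\cap B|^J\big].
\end{align*}
By (d) of Lemma~\ref{lem:reg}, and since $|\omega|\le2n$, the last expectation is at most $N^{\delta J}\Prob(E')$ plus a negligible term. As $n=N^2$ and $a'>N^{-4\delta}/32$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
If $R$ has width $W$, height $H$ and area at most $N^\delta$, then $\int\row^2\le W^2H\le N^{1+\delta}$. So we may assume that its area is greater than $N^\delta$.

Fix a shape $(w,h)$. For a strip $s$, let $X_s$ be the number of $K$-useful boxes of this shape in $s$. Let $J,K'$ be associated with $K$ by Lemma~\ref{lem:plant}, and let $J'$ be associated with $K'$ in the same way. These numbers depend only on $k$ and $K$. There are $O(N^6)$ pairs of boxes. Summing Lemma~\ref{lem:plant} over the pairs in a common strip, and using the first half of \eqref{eq:count}, gives
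\[
\E\sum_sX_s^2\le CN^{5\delta J}\sum_{B'}\Prob(B'\text{ is $K'$-useful})+C.
\]
Apply Lemma~\ref{lem:plant} again, now with $K'$ in place of $K$ and with both boxes equal to $B'$. The second half of \eqref{eq:count} gives
\begin{equation}\label{eq:X}
\E\sum_sX_s^2\le CN^{5\delta(J+J')}\,\frac Nw .
\end{equation}

When (a) and (b) hold, Lemma~\ref{lem:cover} shows that
\[
\row(y)\le\sum_{(w,h)}9\Lambda w\sum_{s:\ \mathrm{dist}(y,s)\le32\Lambda h}X_s .
\]
The outer sum has $O(\log N)$ terms and the inner one has $O(\Lambda)$ terms. A given strip appears for a set of $y$ of measure $O(\Lambda h)$. By Cauchy--Schwarz,
\[
\int_0^N\row(y)^2\,dy\le C\Lambda^4\log N\sum_{(w,h)}w^2h\sum_sX_s^2 .
\]
The integral is always at most $N^3$, so the event where (a) or (b) fails contributes $O(1)$ to its expectation. Since $wh\le1$, the bound \eqref{eq:X} yields
\[
\E\int_0^N\row(y)^2\,dy\le CN^{1+5\delta(4+J+J')}\log^2N .
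\]
As $J$ and $J'$ do not depend on $\delta$, it remains to take $\delta$ small.
\end{proof}

\section{Cutting cycles}\label{sec:cut}

Let $G_1,\dots,G_d$ be functionals as in Section~\ref{sec:chains}, each with its own direction, rectangle and number of chains. Let $F:\R^d\to\R$ be $1$-Lipschitz for the sup norm, and set
\[
f(\omega):=F(G_1(\omega),\dots,G_d(\omega)),\qquad\Phi(\Gamma):=\E f(\omega_\Gamma).
\]
Constants may now also depend on $d$. To \emph{cut} a diagram at a vertex $v$ having an incoming and an outgoing edge is to replace $v$ by two vertices, one for each of the two roles. Cutting a loop produces an isolated edge.

\begin{lem}\label{lem:cut}
Let $\Gamma\in\D_n$ have at least $2n/3$ edges. The following operations change $\Phi(\Gamma)$ by at most the stated amounts.
\begin{enumerate}
\item[(i)] Cutting at a vertex which lies neither on a loop nor on a $2$-cycle: $CN^{-2+\eps}$.
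\item[(ii)] Cutting at a vertex of a $2$-cycle, deleting a $2$-cycle, or deleting an isolated edge: $CN^{-1+\eps}$.
\item[(iii)] Cutting a loop: $1$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (iii) a single point is moved, so each $G_i$ changes by at most $1$.

Next, consider a cut at $v$, with distinct incident edges $(u,v)$ and $(v,w)$. Let $\omega_1$ be the set of points of all the other edges. Let $U'_v$ be a new independent label, and set
\[
p=(U_u,U_v),\qquad q=(U_v,U_w),\qquad q'=(U'_v,U_w).
\]
The point set is $\omega_1\cup\{p,q\}$ before the cut, and $\omega_1\cup\{p,q'\}$ after it. Define
\[
\Delta(p,q):=f(\omega_1\cup\{p,q\})-f(\omega_1\cup\{p\})-f(\omega_1\cup\{q\})+f(\omega_1),
\]
so that $|\Delta|\le2$. The label $U_v$ does not occur in $\omega_1$, so $(\omega_1,q)$ and $(\omega_1,q')$ have the same law. The change in $\Phi$ is therefore
\begin{equation}\label{eq:delta}
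\E\Delta(p,q')-\E\Delta(p,q).
\end{equation}

Let $\omega_0$ be the set of points of the edges not incident to $u$, $v$ or $w$. It comes from a diagram in $\D_n$, it is independent of $(U_u,U_v,U'_v,U_w)$, and $|\omega_1\setminus\omega_0|\le2$. Let $P$ be the union of the sets $P_3(\omega_0)$ associated with $G_1,\dots,G_d$. We now write $\row$ and $\col$ for the measures of the sections of $P$. They satisfy the bounds of Proposition~\ref{prop:key}. By Cauchy--Schwarz, the area $|P|$ satisfies
\begin{equation}\label{eq:area}
\E|P|^2\le CN^{2+\eps}.
\end{equation}

If $\Delta(p,q)\ne0$, then adding $p$ to $\omega_1$ or to $\omega_1\cup\{q\}$ changes some $G_i$. So $p\in P$, by \eqref{eq:piv}. Likewise $q\in P$. The same holds for the pair $p,q'$.

In case (i), the vertices $u,v,w$ are distinct. Hence
\begin{align*}
\Prob(p,q\in P)&=N^{-3}\,\E\int_0^N\row(y)\col(y)\,dy\le CN^{-2+\eps},\\
\Prob(p,q'\in P)&=N^{-4}\,\E|P|^2\le CN^{-2+\eps},
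\end{align*}
and these bound \eqref{eq:delta}.

On a $2$-cycle we have $u=w$. We then use only $\Prob(p\in P)=N^{-2}\E|P|\le CN^{-1+\eps}$.

Finally, deleting a $2$-cycle or an isolated edge removes at most two points. Each is uniform and independent of the remaining point set $\omega_0$. By \eqref{eq:piv}, $f$ changes only if one of them lies in $P$, and it changes by at most $2$. We conclude again by \eqref{eq:area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take for the $G_i$ the $2k$ partial sums of rows and of columns. By Greene's theorem, a $1$-Lipschitz function of $\mathbf E_k$ is a $2$-Lipschitz function of them.

Let $\Gamma(m_1,m_2)$ be the diagram made of $m_1$ loops, $m_2$ $2$-cycles and $n-m_1-2m_2$ isolated edges. Start from the graph of a permutation of type $\mu$, and cut successively at every vertex of the cycles of length at least three. These are at most $n=N^2$ operations of type (i), and they lead to $\Gamma(m_1(\mu),m_2(\mu))$. Their total cost is at most $CN^\eps$. Do the same for $\nu$.

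One passes from $\Gamma(m_1,m_2)$ to $\Gamma(m_1-1,m_2)$ by one operation of type (iii). One passes to $\Gamma(m_1,m_2-1)$ by one of type (ii) followed by one of type (i). Bringing both diagrams down to the smaller values of $m_1$ and $m_2$ proves \eqref{eq:main}. A uniform permutation corresponds to $\Gamma(0,0)$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gue}]
Given its cycle type, $\sigma_n$ is uniform in its class. There is a sequence $\eta_n\to0$ such that, with probability tending to one, $m_1\le\eta_nn^{1/6}$ and $m_2\le n^{2/3-\eps}$. For such classes, Theorem~\ref{thm:main} with exponent $\min(\eps,1/6)/2$ bounds the distance to a uniform permutation by $o(n^{1/6})$. For uniform permutations the statement is proved in \cite{BDJ,BOO,Joh,Oko}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
We use the following results of Baik and Rains \cite[Section 3]{BR2}. Consider a uniform involution of size $n=2m+j$, with $m$ $2$-cycles and $j$ fixed points, and let $m\to\infty$. Then $(\lambda_1-2\sqrt n)/n^{1/6}$ converges to $F_{\rm GSE}$ if $j=\lfloor\alpha\sqrt{2m}\rfloor$ with $0\le\alpha<1$. It converges to $F_{0,v}$ if $j=\lfloor\sqrt{2m}-2v(2m)^{1/3}\rfloor$. For $j=0$, the variable $(\lambda'_1-2\sqrt n)/n^{1/6}$ converges to $F_{\rm GOE}$.

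Let $\nu$ be the class of involutions of size $n$ with $m=m_2(\mu)+\lfloor r(\mu)/2\rfloor$ $2$-cycles. It has $m_1(\mu)$ or $m_1(\mu)+1$ fixed points. By Theorem~\ref{thm:main}, the classes $\mu$ and $\nu$ are at distance $o(n^{1/6})$. Note that $\sqrt{2m}=\sqrt n+O(1)$, and that adding a loop to a diagram raises $\lambda_1$ by $0$ or $1$. The first assertion follows by comparison with the cases $\alpha=0$ and $\alpha$ close to $1$. The second follows by adding or removing $o(n^{1/6})$ loops.
\end{proof}

\begin{rem}\label{rem:rect}
Lemma~\ref{lem:cut} allows arbitrary rectangles. So the bound \eqref{eq:main} also holds for the joint law of any fixed number of point-to-point last passage times in the point sets $\omega_\Gamma$.
\end{rem}

\section{Decreasing subsequences}\label{sec:lds}

We now prove Theorem~\ref{thm:lds}. A decreasing subsequence contains at most one fixed point. So we may delete all loops and assume that $m_1=0$ and $\bar n=n$. The second assertion then follows from Theorem~\ref{thm:main} and the GOE result of Baik and Rains recalled above, by comparison with an involution having at most one fixed point.

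For the first assertion, set $p:=2m_2/n$. We may assume that $p\le p_0$ for a fixed $p_0<1$.

\subsection{Two correlated droplets}

By Lemma~\ref{lem:cut}(i) we may replace the diagram by $\Gamma(0,m_2)$. Next, replace the numbers of $2$-cycles and of isolated edges by independent Poisson variables with the same means. This takes $O(N)$ additions or deletions on average. Outside an event of negligible probability, the number of edges stays between $2n/3$ and $2n$ throughout. By Lemma~\ref{lem:cut}(ii), the expectation of a bounded Lipschitz function of $\chi'_n$ changes by $O(N^{-1/3+\eps})$.

Let $\omega^+$ be the resulting set of points above the diagonal, and $\omega^-$ the transpose of the set of points below it. Each is a Poisson process of intensity $1$. They share a Poisson component of intensity $p$, and their remainders are independent of it and of each other.

A decreasing chain splits at a point $(s,s)$ into a part above the diagonal and a part below. Apply the reflection $y\mapsto N-y$ to $\omega^\pm$, and extend both processes to the whole plane with the same joint structure. Write $L(\omega;z,z')$ for the length of a longest increasing chain of $\omega$ in the rectangle from $z$ to $z'$. Then
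\[
\lambda'_1=\max_{0\le s\le N}\Big(L\big(\omega^+;0,(s,N-s)\big)+L\big(\omega^-;0,(s,N-s)\big)\Big).
\]
Let $z(u,t):=(tN/2+uN^{2/3},\,tN/2-uN^{2/3})$, and define
\[
\mathcal L_N(\omega;u,s;u',t):=\frac{L(\omega;z(u,s),z(u',t))-(t-s)N}{N^{1/3}},\qquad X_N^\pm(u):=\mathcal L_N(\omega^\pm;0,0;u,1).
\]
With this notation,
\begin{equation}\label{eq:two}
\chi'_n=\max_{|u|\le N^{1/3}/2}\big(X_N^+(u)+X_N^-(u)\big).
\end{equation}
For $p=0$ the original point set is a Poisson process, so \eqref{eq:two} converges to $F_{\rm GUE}$ by \cite{BDJ}. We have to show that the limit does not depend on $p$.

\subsection{Asymptotic independence}

Let $f$ be a square integrable function of $M$ independent random elements. We write $f=\sum_{S\subset\{1,\dots,M\}}f_S$ for its Efron--Stein decomposition, and set
\[
\|f\|_{[M]}^2:=\sum_{S\ne\emptyset}p_0^{2|S|}\,\|f_S\|_2^2 .
\]
This defines a seminorm, which is bounded by $\|f\|_2$. We use three known results.

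\begin{enumerate}
\item[(F1)] (Dauvergne and Vir\'ag \cite{DV}.) For a Poisson process of intensity $1$, $\mathcal L_N$ converges in law, uniformly on compact subsets of $\{s<t\}$, to a continuous field $\mathcal L$. Up to constant rescalings of space and height, $\mathcal L$ is the directed landscape \cite{DOV}. Its restrictions to time intervals with disjoint interiors are independent, and its restrictions to adjacent intervals determine its restriction to their union.
\item[(F2)] (Himwich and Parekh \cite{HP}.) The directed landscape is a black noise in time. By Tsirelson's characterization of black noises as those in which every centered variable is sensitive \cite{Tsi}, this means the following. Let $f$ be a square integrable function of $\mathcal L$ on the time interval $[0,1]$. Decompose it with respect to the restrictions of $\mathcal L$ to the intervals $[(i-1)/M,i/M]$. Then $\|f\|_{[M]}\to0$ as $M\to\infty$ along powers of $2$.
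\item[(F3)] (Baik and Rains \cite{BR2}.) Let $L_T$ be the length of a longest increasing chain of a Poisson process of intensity $1$ in the triangle $\{x,y\ge0,\ x+y\le T\}$. Then $(L_T-T)/T^{1/3}$ is tight as $T\to\infty$. Indeed, $2L_T$ is the longest decreasing subsequence of a poissonized involution without fixed points.
\end{enumerate}

The next lemma is a noise sensitivity statement in the sense of \cite{BKS}. Passing from a black scaling limit to the sensitivity of the discrete model is an idea of Tsirelson; see also \cite{HP}.

\begin{lem}\label{lem:ns}
Let $u_1,\dots,u_d\in\R$, and let $F_1,F_2:\R^d\to\R$ be bounded and continuous. Set $f_N=F_1((X_N^+(u_j))_j)$ and $g_N=F_2((X_N^-(u_j))_j)$. Then $\Cov(f_N,g_N)\to0$, uniformly in $p\le p_0$.
\end{lem}

\begin{proof}
Both variables depend only on the region $0\le x+y\le N$. Cut it into $M$ slabs $(i-1)N/M\le x+y<iN/M$. The restrictions of the pair $(\omega^+,\omega^-)$ to the slabs are independent.

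In each slab, $\omega^-$ is obtained from $\omega^+$ by keeping each point with probability $p$ and adding an independent Poisson process of intensity $1-p$. By Mehler's formula \cite{LPS}, the associated conditional expectation operator multiplies the $j$-th chaos by $p^j$. So it has norm at most $p$ on centered functions of one slab. Taking tensor products, we get
\[
|\Cov(f_N,g_N)|\le\sum_{S\ne\emptyset}p^{|S|}\|(f_N)_S\|_2\,\|(g_N)_S\|_2\le\|f_N\|_{[M]}\,\|F_2\|_\infty .
\]

Let $Y_i^N$ be the array of values of $\mathcal L_N(\omega^+;\cdot)$ at rational arguments with both times in $[(i-1)/M,i/M]$. It is almost surely a function of the $i$-th slab. Let $Y_i$ be the same array for $\mathcal L$, and let $f=F_1((\mathcal L(0,0;u_j,1))_j)$. By (F1), $(Y^N,f_N)$ converges in law to $(Y,f)$, and $f$ is a measurable function of $Y=(Y_1,\dots,Y_M)$.

Given $\eta>0$, choose a bounded continuous $\Psi$ with $\|f-\Psi(Y)\|_2<\eta$. Then $\limsup\|f_N-\Psi(Y^N)\|_2\le\eta$. The quantity $\|\Psi(Y^N)\|_{[M]}^2$ is a fixed linear combination of the expectations $\E[\Psi(Y^N)\Psi(\tilde Y^N)]$, where $\tilde Y^N$ is obtained from $Y^N$ by resampling some of the $M$ coordinates. So it converges to $\|\Psi(Y)\|_{[M]}^2$. It follows that
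\[
\limsup_{N\to\infty}\|f_N\|_{[M]}\le\|f\|_{[M]}+2\eta .
\]
Let $\eta\to0$, and then let $M\to\infty$ using (F2).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:lds}]
We first localize the maximum in \eqref{eq:two}. Fix $S>0$, and set
\[
s_0=N/2+SN^{2/3},\qquad\kappa=\sqrt{(N-s_0)/s_0}<1 .
\]
For $s\ge s_0$, the rectangle from $0$ to $(s,N-s)$ lies in the triangle $\{x,y\ge0,\ \kappa x+y/\kappa\le T\}$, where
\[
T=2\sqrt{s_0(N-s_0)}\le N-2S^2N^{1/3}.
\]
The map $(x,y)\mapsto(\kappa x,y/\kappa)$ preserves areas and chains. By (F3), and by symmetry in $u$, we get
\[
\lim_{S\to\infty}\limsup_{N\to\infty}\Prob\Big(\sup_{|u|\ge S}X_N^\pm(u)>-S^2\Big)=0 .
\]
The variables $X_N^\pm(0)$ are tight. So, up to an arbitrarily small probability, the maximum in \eqref{eq:two} is attained in a fixed compact interval. By (F1), it is then approximated in probability by the maximum over a fixed finite grid.

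Both approximations involve only the marginal laws of $X_N^+$ and $X_N^-$, so they are uniform in $p$. On the finite grid, Lemma~\ref{lem:ns} shows that $(X_N^+,X_N^-)$ converges to a pair of independent copies of $\mathcal L(0,0;\cdot,1)$, whatever the sequence $p\le p_0$. Hence \eqref{eq:two} has the same limit as for $p=0$, which is $F_{\rm GUE}$.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that, at the edge of the Robinson--Schensted shape, a conjugacy class with $O(\sqrt n)$ fixed points behaves like a two-parameter model. That model consists of independent uniform points, symmetric pairs of points, and points on the diagonal. Its two solvable ends are the Schur processes with empty boundaries and with one free boundary, and their limit laws extend to polynomially large neighborhoods of these ends.

We have not identified the limit law of the two-parameter model everywhere. For increasing subsequences, Theorem~\ref{thm:main} applies between the ranges of Corollaries~\ref{cor:gue} and~\ref{cor:free}, but gives no explicit law there. That region includes $m_2=0$ with $m_1$ of order $\sqrt n$, which is the slow bond problem \cite{BSS,SSZ}. For decreasing subsequences, only the window from $r\approx\bar n^{2/3}$ to $r=o(\bar n)$ is left. The onset of chaos found in \cite{GH} suggests that the passage from GOE to GUE takes place at $r\approx\bar n^{5/6}$. We do not prove this.

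\appendix
\section{Elementary estimates}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
The non-loop edges of $\Gamma$ can be split into three sets of vertex-disjoint edges. Each set gives at most $2n$ independent uniform points, and one of them gives at least $n/9$. The loops give at most $AN$ independent uniform points on the diagonal. A rectangle of area $S$ contains on average at most $2S$ points of non-loop edges, and at most $A\sqrt S$ points of loops. Binomial tail bounds now give (d).

For (a), a rectangle of area at least $N^{\delta/2}$ contains a product of dyadic intervals of area at least $N^{\delta/2}/16$. There are $O(N^3)$ such products. Each is empty with probability at most $\exp(-N^{\delta/2}/144)$.

For (c), at most $2n$ independent uniform points contain a chain of length $j$ with probability at most $\binom{2n}{j}/j!\le(2e^2n/j^2)^j$. Take $j=\lfloor n^{3/4}/4\rfloor$, and add up the three sets and the loops.

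We turn to (b). A rectangle of area at most $N^\delta$ lies in one of area exactly $N^\delta$. The latter lies in a product $Q=I\times I'$ of area $S\le16N^\delta$, where each of $I$ and $I'$ is a union of at most two adjacent dyadic intervals of equal length. Only $O(N^3)$ such products are needed. Fix one of them, and note that $|I\cap I'|\le\sqrt S$.

For distinct edges $e,e'$, let $A_{e,e'}$ be the event that their points lie in $Q$ and form a close pair. We bound the sum of the probabilities of these events in three cases.
\begin{itemize}
\item \emph{The edges are vertex-disjoint and $e'$ is not a loop.} The points of the square which are close to a given point have total area $O(a\log N)$. The contribution is $O((S+\sqrt S)\,a\log N)$.
\item \emph{The edges are two loops, or they form a $2$-cycle.} There are $O(N^2)$ such pairs. The two labels involved must lie in $I\cap I'$ and differ by less than $\sqrt a$. The contribution is $O(\sqrt{Sa})$.
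\item \emph{The edges are $(u,v)$ and $(v,w)$ with $u\ne w$.} There are $O(N^2)$ such pairs, and each has probability at most $|I|\,|I\cap I'|\,|I'|/N^3$. The contribution is $O(S^{3/2}/N)$.
\end{itemize}
As $a=N^{-4\delta}$ and $\delta<1/4$, the total is $O(N^{-\delta})$.

Let $t=\lceil6/\delta\rceil$ and $\ell=10t$. A pair of edges shares a vertex with at most four other edges. So among $5t$ disjoint pairs of edges there are $t$ pairs which involve mutually disjoint sets of vertices. For such pairs the events $A_{e,e'}$ are independent. Hence $Q$ contains $\ell/2$ disjoint close pairs with probability at most $(CN^{-\delta})^t=O(N^{-6})$. A union bound over $Q$ finishes the proof.
\end{proof}

\end{document}
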